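\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\pf}{\noindent\textit{Proof.} }
\newcommand{\fin}{\hfill$\diamond$\vskip12pt}

\begin{document}

\title{Finite-time collapse and velocity blow-up for a 2D chemotaxis-fluid system with buoyancy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the doubly parabolic Keller-Segel system in $\R^2$, coupled by transport and buoyancy to the Navier-Stokes equations. For every potential and every initial flow, solutions of mass at most $8\pi$ are global, while each larger mass admits finite-time blow-up. No symmetry is assumed. At any blow-up time at which the second moment stays bounded, the density converges to an integrable function plus finitely many Dirac masses $8\pi k_j\delta_{x_j}$, $k_j\in\N$. The moment condition is automatic for data with an algebraic lower bound. The vorticity does not concentrate, but the velocity acquires at $x_j$ a logarithmic singularity with coefficient $k_j\nabla\phi(x_j)$. The free energy is not monotone for this system. We replace its monotonicity by an estimate showing that an aggregate which is too concentrated cannot spread out again.
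\end{abstract}

\section{Introduction}

This paper deals with the chemotaxis-Navier-Stokes system
\begin{equation}\label{sys}
\begin{cases}
\partial_tn+u\cdot\nabla n=\Delta n-\nabla\cdot(n\nabla c),\\[1mm]
\tau(\partial_tc+u\cdot\nabla c)=\Delta c-\gamma c+n,\\[1mm]
\partial_tu+u\cdot\nabla u=\Delta u+\nabla P+n\nabla\phi,\qquad\nabla\cdot u=0,
\end{cases}
\qquad x\in\R^2,\ t>0,
\end{equation}
with constants $\tau>0$ and $\gamma\ge0$. Cells of density $n$ secrete a chemical $c$ and swim up its gradient. Both are carried by a fluid with velocity $u$ and pressure $P$, which the cells drive through a given potential $\phi$. Gravity corresponds to a constant $\nabla\phi$. We prescribe $n_0$, $c_0$ and the initial vorticity $\zeta_0$, and recover $u$ from $\zeta=\partial_1u_2-\partial_2u_1$ by the Biot-Savart law. The mass $M=\int n$ is conserved.

Ferreira and Lima \cite{FL} solved the analogous system with a consumed signal for arbitrary finite measures $n_0,\zeta_0$ and small $\|c_0\|_\infty$. They were motivated by the expectation that a singularity of a chemotaxis-fluid system would be a concentration of mass or vorticity, at points or along curves. For the standard consumption models the known results give regularity \cite{Win12,SWY}. We therefore take up the question for \eqref{sys}, where the signal is produced. Do singularities form in the presence of the fluid, and what do they look like?

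We first recall the case without fluid. For $\tau=0$, blow-up produces finitely many Dirac masses with quantized weights \cite{SS,Suz}, and a weight $16\pi$ can occur \cite{CGMN}. For the doubly parabolic system in the plane, solutions are global when $M\le8\pi$ \cite{CC,Miz13,Hos}. Radial solutions of larger mass may blow up in finite time \cite{HV,Sch,Miz20}. The energy method of Winkler \cite{Win13} and its logarithmic versions \cite{MLL} also rely on radial symmetry. Without symmetry, Horstmann and Wang \cite{HW} obtained blow-up in finite or infinite time in bounded domains. Nagai, Senba and Suzuki \cite{NSS} proved that a Dirac mass forms at each isolated blow-up point, and that all blow-up points are isolated if the free energy stays bounded below. Quantization for $\tau>0$ is listed as open in \cite{Soga}.

Less is known when the fluid is present. Winkler \cite{Win20} proved boundedness of small-mass solutions in planar domains, and the optimal mass threshold is studied in the recent work \cite{DWZ}. For $\tau=0$, mixing flows and buoyancy-driven flows can suppress blow-up \cite{KX,HKY}, while Li and Zhou \cite{LZ} constructed a blow-up solution in $\R^3$. We know of no published proof of finite-time blow-up for \eqref{sys} outside symmetric configurations in which the fluid plays no role.

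Our results are as follows. For every $\phi$ and $\zeta_0$, data with very negative free energy blow up in finite time, and such data exist for every $M>8\pi$ (Theorem \ref{Tblow}). All solutions with $M\le8\pi$ are global (Theorem \ref{Tglobal}). Next, let $T$ be a finite blow-up time, and suppose that $n_0$ is bounded below by a multiple of a negative power of $1+|x|$, or that $\int|x|^2n$ stays bounded. Then (Theorem \ref{Tstruct})
\begin{equation}\label{main}
n(t)\rightharpoonup n_T+\sum_{j=1}^J8\pi k_j\delta_{x_j}\quad(t\to T),\qquad
\lim_{\e\to0}\frac{(e^{\e\Delta}u(T))(x_j)}{\log(1/\e)}=k_j\nabla\phi(x_j),
\end{equation}
where $n_T\in L^1$ and $k_j\in\N=\{1,2,\dots\}$, and $\zeta(t)$ converges in $L^1$. Thus mass concentrates at points and never on curves, vorticity does not concentrate, and under gravity the velocity blows up.

The last fact is the source of the difficulty. An aggregate of width $\lambda$ creates a velocity of order $|\log\lambda|$, and the resulting error in the energy balance is of order $|\log\lambda|^3$. We must therefore bound $\lambda$ from below. Proposition \ref{Pkey} does this polynomially in terms of the maximal function of the dissipation and of these errors, which closes the estimate. The idea is that a very narrow aggregate is close to a stationary bubble of mass $8\pi$, and the surrounding cells push its mass above $8\pi$. A virial inequality then forces collapse, unless the flow or the lag of the chemical reopens the bubble. To leading order the flow cannot do so because it is incompressible, and the lag contributes a time derivative with a favorable sign.

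Several tools come from earlier work. The truncated moment is that of \cite{BCKZ}. Integrals of powers of $n$ with weights depending on $c$ appear in \cite{Tao}. The quantity $c_{zz}-\frac12c_z^2$ is classical for Liouville's equation \cite{CW}, and modulation of bubbles is used in \cite{Sch}. The quantization argument adapts ideas of \cite{LS,Suz}, and Lemma \ref{Lreg} is of the type found in \cite{NSS,SS}.

Section \ref{S2} fixes the setting and gives the bounds that follow from conservation of mass. Section \ref{S3} studies nearly stationary states. Section \ref{S4} contains the main a priori estimate, and Section \ref{S5} derives the results on blow-up and global existence.

\section{Preliminaries}\label{S2}

We write $\jx=(1+|x|^2)^{1/2}$ and $\langle f\rangle_{p,U}=(|U|^{-1}\int_U|f|^p)^{1/p}$. We fix a smooth radial function $0\le\eta\le1$ that equals $1$ on $B_1$ and is supported in $B_2$.

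Throughout, $\nabla\phi$ is bounded and uniformly H\"older continuous, and the data satisfy
\begin{equation}\label{data}
n_0,c_0\ge0,\quad n_0\not\equiv0,\qquad \jx^2n_0,\ c_0,\ \Delta c_0,\ \zeta_0\in L^1,\qquad n_0,\ \nabla c_0,\ \zeta_0\in L^\infty.
\end{equation}
This class is subcritical, and the usual contraction argument gives a unique mild solution on a maximal interval $[0,T_{\max})$. For $t>0$ the solution is classical and again satisfies \eqref{data}, with $n>0$, $c\in H^2$ and $\nabla n,D^2c\in L^\infty$. If $T_{\max}<\infty$, then $n$ is unbounded.

Put $\mu=\log n-c$, $\dot c=\partial_tc+u\cdot\nabla c$ and $g=\Delta c+n=\tau\dot c+\gamma c$. Define
\begin{gather*}
F=\int\Big(n\log n-nc+\frac{|\nabla c|^2+\gamma c^2}2\Big),\qquad D=\int n|\nabla\mu|^2+\tau\int\dot c^2,\\
H=\int n\log_+n,\qquad I=\int|x|^2n,\qquad A=2+D+\|u\|_\infty^4+\|\nabla c\|_2^4+H^2.
\end{gather*}
Differentiation gives $F'+D=\int nu\cdot\nabla\mu+\tau\int\dot c\,u\cdot\nabla c$, so
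\begin{equation}\label{energy}
F'+\tfrac12D\le\tfrac12\|u\|_\infty^2\big(M+\tau\|\nabla c\|_2^2\big).
\end{equation}
The function $A$ is lower semicontinuous and locally integrable on $[0,T_{\max})$. Also $\partial_tn+\nabla\cdot(nv)=0$, where $v=u-\nabla\mu$ and $\int n|v|^2\le CA$. Hence, for Lipschitz $\theta$,
\begin{equation}\label{transport}
\Big|\frac d{dt}\int\theta n\Big|+\Big|\frac d{dt}\Big(\int\theta^2n\Big)^{1/2}\Big|\le C\|\nabla\theta\|_\infty A^{1/2}.
\end{equation}

\begin{definition}
Let $K\ge2$ and $0<T\le\min\{K,T_{\max}\}$. We say that \textbf{Condition A} holds on $[0,T)$ if
\begin{equation}\label{K}
\|\jx^2n_0\|_1+\|c_0\|_1+\|\Delta c_0\|_1+\|\zeta_0\|_1+\|\zeta_0\|_\infty+\|\nabla\phi\|_\infty\le K,\qquad F(0)\le K,
\end{equation}
and $n_0\ge e^{-K(1+\omega)}$, where one of the following cases occurs:
\begin{itemize}
\item[$(a)$] $\omega(x)=\log\jx$;
\item[$(b)$] $\omega(x)=|x|^2$ and $I\le K$ on $[0,T)$;
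\item[$(c)$] $\omega(x)=|x|^2$ and $M\le8\pi$.
\end{itemize}
\end{definition}

Here and in Section \ref{S4} we assume Condition A, and constants depend only on $K,\tau,\gamma$ and the exponents involved. Let $\mathcal O(x,t)=t^{-1}\mathcal O(x/\sqrt t,1)$ be the kernel of $e^{t\Delta}\mathbb P$, where $\mathbb P$ is the Leray projector. Recall that $|\nabla^k\mathcal O|\le C(|x|^2+t)^{-1-k/2}$ and $\mathcal O(0,1)=\frac1{8\pi}\mathrm{Id}$. We split $u=u^L+u^R$, with
\[
u^L(t)=e^{t\Delta}u_0+\int_0^t\mathcal O(t-s)*(n\nabla\phi)(s)\,ds.
\]

\begin{lemma}\label{Lbasic}
On $[0,T)$ we have $\|u^R\|_\infty\le C$ and $\|u\|_p\le C_p$ for $3\le p<\infty$. Moreover, with one constant $C$ for all $1\le p<\infty$, $1\le q<2$, $x\in\R^2$ and $r>0$,
\begin{equation}\label{cb}
\|c\|_p\le Cp,\qquad\|\nabla c\|_q\le\frac C{2-q},\qquad\int_{B_r(x)}|\nabla c|\le Cr.
\end{equation}
Finally, $\zeta$ extends to an element of $C([0,T];L^q)$ for $1\le q<2$.
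\end{lemma}

\pf Since $\|\mathcal O(t)\|_p\le Ct^{-1+1/p}$, the field $u^L$ is bounded in $L^p$ for $3\le p<\infty$. The energy estimate
\[
\frac d{dt}\|u^R\|_2^2+\|\nabla u^R\|_2^2\le C\|u^L\|_4^4(1+\|u^R\|_2^2)
\]
bounds $u^R$ in $L^\infty_tL^2_x$ and $u$ in $L^4_{t,x}$. Parabolic fractional integration gives $\|u^R\|_{L^{12}_{t,x}}\le C\|u\otimes u\|_{L^3_{t,x}}$. Divide $[0,T)$ into boundedly many intervals on which $\|u\|_{L^4_{t,x}}$ is small. H\"older's inequality then bounds $u$ in $L^{12}_{t,x}$ on these intervals successively. Thus $u\otimes u\in L^6_{t,x}$, which bounds $u^R$ in $L^\infty$.

Use Duhamel's formula for $\nabla c$ and for $\zeta$, together with $\|\nabla e^{t\Delta}\|_{1\to3/2}\le Ct^{-5/6}$ and $\|u\|_3\le C$. The singular Gronwall lemma bounds $\nabla c$ and $\zeta$ in $L^{3/2}$. Hence $u\cdot\nabla c$ and $u\zeta$ are bounded in $L^1$, and the assertion on $\zeta$ follows from its Duhamel formula. Since $c_0=\int_0^\infty e^{-s}e^{s\Delta}(c_0-\Delta c_0)\,ds$, we can now write $c(t)=\int_0^\infty e^{s\Delta}f_s\,ds$ with $\|f_s\|_1\le Ce^{-s}$. The heat kernel estimates give \eqref{cb}. For the last bound use $\|\nabla e^{s\Delta}f\|_{L^1(B_r(x))}\le C\min\{s^{-1/2},r^2s^{-3/2}\}\|f\|_1$.\fin

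\section{Nearly stationary states}\label{S3}

In this section time is frozen. A \emph{state} is a pair $0<n\in C^1$, $c\in C^2\cap H^2$ such that $\int n\le K$ and the last bound in \eqref{cb} holds with a fixed constant. With $\mu=\log n-c$ and $g=\Delta c+n$, its \emph{defect} is
\[
\mathcal D(U)=\int_U\big(n|\nabla\mu|^2+g^2\big),\qquad\mathcal D=\mathcal D(\R^2).
\]
Along a solution, $\mathcal D\le CA$. The scaling $(n,c)\mapsto(r^2n(x_0+r\,\cdot),c(x_0+r\,\cdot))$ preserves states and multiplies $\mathcal D$ by $r^2$. We decompose
\[
\nabla c=E[n]+h,\qquad E[n](x)=-\frac1{2\pi}\int\frac{x-x'}{|x-x'|^2}\,n(x')\,dx'.
\]
The field $h$ is curl free, has divergence $g$, and is bounded in $L^1(B_4(x))$. Therefore
\begin{equation}\label{h}
\|h\|_{H^1(B_2(x))}\le C(1+\mathcal D^{1/2})\quad\text{for all }x.
\end{equation}
The \emph{bubbles} are
\[
U_{\lambda,\xi}=-2\log(\lambda^2+|x-\xi|^2),\qquad Q_{\lambda,\xi}=-\Delta U_{\lambda,\xi}=\frac{8\lambda^2}{(\lambda^2+|x-\xi|^2)^2}.
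\]
They satisfy $\int Q_{\lambda,\xi}=8\pi$ and $\int|x-\xi|Q_{\lambda,\xi}=4\pi^2\lambda$.

\begin{lemma}\label{Lsmall}
There is an absolute $\e_1\in(0,1)$ such that $\int_{B_{2r}(x)}n\le\e_1$ implies
\[
\int_{B_r(x)}\big(n^2+|\nabla\sqrt n|^2\big)\le Cr^{-2}\int_{B_{2r}(x)}n+C\mathcal D(B_{2r}(x)).
\]
\end{lemma}

\pf Take $r=1$ and $x=0$. Expanding the square and integrating by parts,
\[
\int\eta^2n|\nabla\mu|^2=\int\eta^2\big(4|\nabla\sqrt n|^2+n|\nabla c|^2+2n(g-n)\big)+4\int\eta n\nabla\eta\cdot\nabla c.
\]
Hence $4\int\eta^2|\nabla\sqrt n|^2\le\mathcal D(B_2)+3\int\eta^2n^2+4\int n|\nabla\eta|^2$. The embedding $W^{1,1}\subset L^2$ gives $\int\eta^2n^2\le C\e_1\int(\eta^2|\nabla\sqrt n|^2+n|\nabla\eta|^2)$. For small $\e_1$ the two inequalities give the claim.\fin

The next result describes concentration below the scale set by the defect. Its errors are powers of the radius, which is essential in Section \ref{S4}.

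\begin{proposition}[Bubble profile]\label{Pbubble}
There is $\e_2>0$ with the following property. Suppose that $1+\mathcal D+\|\nabla c\|_2^2\le L$, $Lr\le\e_2$ and $\int_{B_r(x_0)}n\ge\e_1$. Then there are $\lambda>0$ and $\xi$, with $\lambda+|\xi-x_0|\le Cr$, such that
\begin{align}
r_j^2\langle n-Q_{\lambda,\xi}\rangle_{3/2,\Omega_j}&\le C\min\big\{(Lr_j)^{1/2},\ \lambda^2r_j^{-2}+Lr_j^2\big\},\label{S1}\\
\|\nabla c-\nabla U_{\lambda,\xi}\|_{L^2(B_{r_j}(\xi))}&\le C(Lr_j)^{1/2}\label{Sc}
\end{align}
whenever $j\ge0$ and $Lr_j\le\e_2$. Here $r_j=2^j\lambda$, $\Omega_0=B_\lambda(\xi)$ and $\Omega_j=B_{r_j}(\xi)\setminus B_{r_{j-1}}(\xi)$.
\end{proposition}

\pf Let $z=x_1+ix_2$, $S=c_{zz}-\frac12c_z^2\in L^2$ and $w=e^{-c/2}$. Then
\[
w_{zz}=-\tfrac12Sw,\qquad4S_{\bar z}=g_z-(gc_z+n\mu_z),\qquad\|gc_z+n\mu_z\|_1\le CL.
\]
By Liouville's theorem, $4S$ is the Beurling transform of $g$ minus $\frac1{\pi z}*(gc_z+n\mu_z)$. So $\langle S\rangle_{3/2,B}\le CL/R$ for every disc $B$ of radius $R$.

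Since $w$ is real, $w_{zz}$ determines the trace-free part $(D^2w)^\circ$ of its Hessian. Also $\nabla\Delta w=2\nabla\cdot(D^2w)^\circ$. By Ne\v cas' inequality, $\Delta w$ is controlled in $L^{3/2}(B)$, up to a constant, by $w_{zz}$. Let $\mathcal P=\mathrm{span}\{1,x_1,x_2,|x|^2\}$ and
\[
[f]_B=\sup_B|f|+R\langle\nabla f\rangle_{4,B}+R^2\langle D^2f\rangle_{3/2,B}.
\]
The Sobolev-Poincar\'e inequality yields $P_B\in\mathcal P$ with
\begin{equation}\label{korn}
[w-P_B]_B\le CLR\sup_Bw.
\end{equation}

We first locate the center. Let $R=\kappa r$, where $\kappa$ is large and then $\e_2$ is small. For $r\le s\le R$ we have $-\int_{B_s(x_0)}\Delta c\ge\e_1/2$. So the circular mean of $c$ drops by at least $\frac{\e_1}{4\pi}\log\kappa$ between the radii $r$ and $R$, and
\[
\inf_{B_r(x_0)}w\le\kappa^{-\e_1/8\pi}\sup_{B_R(x_0)}w.
\]
The only element of $\mathcal P$ that vanishes at $0$, is nonnegative on $B_1$ and has supremum $1$ there is $|x|^2$. By \eqref{korn} and compactness, we can thus fix $\kappa$ and $\e_2$ so that $w/\sup_{B_R(x_0)}w$ differs from $|x-x_0|^2/R^2$ by at most $1/100$ on $B_R(x_0)$. Then $w$ attains its minimum over this disc at some $\xi\in B_{R/4}(x_0)$, and there is $\lambda<R/2$ with $\sup_{B_\lambda(\xi)}w=2w(\xi)$.

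Translate so that $\xi=0$, and multiply $w$ by a constant so that $w(0)=\lambda^2$. Write $P_{B_\lambda}=a|x|^2+b\cdot x+d$ and $\delta=L\lambda$. By \eqref{korn}, $|a|\le C$, $|d-\lambda^2|\le C\delta\lambda^2$ and $P_{B_\lambda}\ge(1-C\delta)\lambda^2$ on $B_\lambda$. Evaluating at $-\sqrt\delta\lambda b/|b|$ gives $|b|\le C\sqrt\delta\lambda$. The definition of $\lambda$ then gives $|a-1|\le C\sqrt\delta$.

Let $W=\lambda^2+|x|^2$ and $e_j=r_j^{-2}[w-W]_{B_{r_j}}$. For $P\in\mathcal P$ and $i\le j$ we have $r_j^{-2}[P]_{B_{r_j}}\le Cr_i^{-2}\sup_{B_{r_i}}|P|$. Telescoping the polynomials $P_{B_{r_i}}$ gives
\[
e_j\le C(L\lambda)^{1/2}+CL\sum_{i\le j}r_i(1+e_i).
\]
After decreasing $\e_2$, we obtain $e_j\le C(Lr_j)^{1/2}$ for $Lr_j\le\e_2$. On $\Omega_j$ both $w$ and $W$ are then comparable to $r_j^2$. Now $c-U_{\lambda,0}=-2\log(w/W)+\text{const}$ and $n-Q_{\lambda,0}=g-\Delta(c-U_{\lambda,0})$. This gives \eqref{Sc} and the first bound in \eqref{S1}.

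Finally, $f=w\sqrt n$ satisfies $\nabla f=\frac12w\sqrt n\,\nabla\mu$, so $\|\nabla f\|_{L^2(B_{r_j})}\le CL^{1/2}r_j^2$. Its mean over $B_\lambda$ is at most $C\lambda$, by the mass bound. Poincar\'e's inequality and telescoping give $\langle f\rangle_{3,B_{r_j}}\le C(\lambda+L^{1/2}r_j^2)$. Thus $\langle n\rangle_{3/2,\Omega_j}\le C(\lambda^2r_j^{-4}+L)$. The same bound holds for $Q_{\lambda,0}$, and \eqref{S1} follows.\fin

Without control of $\|\nabla c\|_2$, several bubbles may gather at one point. Their total mass is still quantized.

\begin{proposition}[Quantization]\label{Pquant}
Let $(n_k,c_k)$ be states with bounded defects, and let $n_k\rightharpoonup\nu$ vaguely. Then $\nu$ is the sum of a function $f\in L^1$ and finitely many atoms with masses in $8\pi\N$. Away from the atoms, $n_k\to f$ in $L^1_{loc}$.
\end{proposition}

\pf By Lemma \ref{Lsmall}, $\sqrt{n_k}$ is bounded in $H^1$ near each point $x$ with $\nu(\{x\})<\e_1$. This shows that all atoms have mass at least $\e_1$, and proves everything except quantization. We show by induction on $j$ that, for all such sequences, atoms of mass at most $j\e_1/2$ are quantized. The case $j=1$ is empty.

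Consider an atom of mass $m\le(j+1)\e_1/2$. After a translation and a dilation, it is at $0$ and $\nu(\overline{B_4})<m+\e_1/4$. Let $B_{\rho_k}(x_k)$ be a smallest disc with center in $\overline{B_1}$ and $n_k$-mass $m-\e_1/2$. Then $x_k\to0$ and $\rho_k\to0$. Rescale this disc to $B_1$. The new states $(n_k',c_k')$ have defects tending to $0$. Along a subsequence, $n_k'\rightharpoonup\nu'$ and, after subtracting constants, $c_k'\to c'$ in $L^1_{loc}$, where $-\Delta c'=\nu'$. The total mass $m'$ of $\nu'$ lies in $[m-\e_1/2,m]$. By minimality of $\rho_k$, each atom of $\nu'$ has mass at most $m-\e_1/2$, so it is quantized.

Away from these atoms $c_k'\to c'$ locally uniformly and $\nabla(n_k'e^{-c_k'})^{1/2}\to0$ in $L^2_{loc}$. So the regular part of $\nu'$ is $\kappa e^{c'}$ for a constant $\kappa\ge0$. If there is an atom at $y$, then $c'+4\log|x-y|$ is superharmonic and $e^{c'}$ is not integrable near $y$. In that case $\kappa=0$. If there is no atom, we apply the theorem of Chen and Li \cite{CL}: a solution of $-\Delta V=e^V$ in $\R^2$ with $\int e^V<\infty$ has $\int e^V=8\pi$. In both cases $m'\in8\pi\N$.

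It remains to show that $m=m'$. Let $X_r=(x-x_k)\eta((x-x_k)/r)$ and
\[
\Pi_k(r):=\int n_k\big(\nabla\cdot X_r+X_r\cdot E[n_k]\big)=-\int n_kX_r\cdot(\nabla\mu_k+h_k).
\]
For large $k$, the mass in $B_4\setminus B_{\rho_k}(x_k)$ is less than $\e_1$. On each annulus $r<|x-x_k|<2r$ with $2\rho_k\le r\le1/2$, Lemma \ref{Lsmall} gives $\|n_k\|_2\le C/r$, and \eqref{h} gives $\|h_k\|_2\le Cr^{1/2}$. Summing over dyadic annuli,
\[
|\Pi_k(b)-\Pi_k(a)|\le Cb^{1/2}\qquad(2\rho_k\le a<b\le1/4).
\]
Let $m_k(r)=\int_{B_r(x_k)}n_k$ and $p(s)=2s-s^2/4\pi$. After symmetrization, the double integral in $\Pi_k(r)$ has kernel $-\frac1{4\pi}(X_r(x)-X_r(x'))\cdot(x-x')/|x-x'|^2$. This equals $-1/4\pi$ on $B_r(x_k)^2$, vanishes if both points are outside $B_{2r}(x_k)$, and is bounded by $C\min\{1,r/|x-x'|\}$. Hence, for $R\ge4$,
\[
|\Pi_k(r)-p(m_k(r))|\le C\big(m_k(Rr)-m_k(r)\big)+C/R.
\]
Take $a=R\rho_k$ and $b=R^{-2}$. Letting $k\to\infty$ and then $R\to\infty$ gives $p(m)=p(m')$. As $p$ is injective on $[8\pi,\infty)$, we get $m=m'$.\fin

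\section{A priori estimates up to the maximal time}\label{S4}

Assume Condition A and put $\mathcal B(t)=\int_0^tA$. For $0<t<T'<T$, define
\[
\Lambda(t)=\frac1t+\frac1{T'-t}+\sup\Big\{\frac1{b-a}\int_a^bA:\ 0\le a\le t\le b\le T',\ a<b\Big\}.
\]
Then $\Lambda\ge A\ge2$, and $I\le C\Lambda$ by \eqref{transport}. The weak type bound for the maximal function gives
\begin{equation}\label{weak}
|\{t\in(0,T'):\Lambda(t)>s\}|\le C(1+\mathcal B(T'))/s.
\end{equation}

\begin{lemma}[Lower bound]\label{Llow}
We have $-\log n(x,t)\le C(\log\Lambda(t)+\omega(x))$.
\end{lemma}

\pf We work with $n+\delta$, $0<\delta<1$, and obtain bounds independent of $\delta$. For a weight $\varpi>0$ and $\sigma\in(0,1)$, set $Z=(n+\delta)^{-\sigma}e^{-c}\varpi$. Write $a=\nabla\log(n+\delta)$, $b=\nabla c$, $k=\nabla\log\varpi$ and $\vartheta=n/(n+\delta)$. Then
\begin{align*}
\frac d{dt}\int Z=\int Z\Big\{&\sigma\big(k-(\sigma+1)a-b\big)\cdot(a-\vartheta b)+\frac1\tau(k-\sigma a-b)\cdot b\\
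&+\frac{\gamma c-n}\tau+u\cdot k+\partial_t\log\varpi\Big\}.
\end{align*}
For $\sigma$ small in terms of $\tau$, the first line in braces is at most $-\frac\sigma2|a|^2-\frac1{2\tau}|b|^2+C|k|^2$. Since $c+|u|^2$ is bounded in $L^2$, we have $\int Z(c+|u|^2)\le\e\|\nabla\sqrt Z\|_2^2+C_\e\int Z$. As $\nabla\log Z=k-\sigma a-b$, we conclude that
\[
\frac d{dt}\int Z\le\int Z\big(C+C_1|k|^2+\partial_t\log\varpi\big),
\]
with $C_1$ independent of $\sigma$. In case $(a)$ take $\varpi=\jx^{-4}$. Otherwise take $\varpi=\exp\big(-\frac{|x|^2}{4C_1(2K-t)}\big)$. For $\sigma$ small in terms of $K$, the initial integral is bounded, and so $\int Z\le C$ on $[0,T)$.

Let $f=\log(e+(n+\delta)^{-1})$ and $\theta=e^{-\langle x-x_0\rangle}$. We have $f\le C(1+c+\omega+\log_+Z)$ and $\log_+Z\le pZ^{1/p}$. Hence \eqref{cb} gives
\begin{equation}\label{start}
\|\theta f\|_p\le C(p+\omega(x_0)),\qquad p\ge2.
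\end{equation}
Because $\nabla\cdot(u+\nabla c)=g-n\le|g|$, the function $f\ge1$ satisfies
\[
\partial_tf+(u+\nabla c)\cdot\nabla f-\Delta f\le|g|f.
\]
Let $V=(\theta f)^{p/2}$. Testing, and using the same bound on the divergence, we get
\[
\frac d{dt}\|V\|_2^2+\|\nabla V\|_2^2\le C\int V^2\big(p^2+p|g|+p|u|+p|\nabla c|\big)\le\frac12\|\nabla V\|_2^2+Cp^3A\|V\|_2^2.
\]
The last step uses the Gagliardo-Nirenberg inequalities and $\|u\|_3+\|\nabla c\|_{3/2}\le C$.

Fix $t$, and let $J_p=[t-(2p^3\Lambda(t))^{-1},t]$ and $a_p=\sup_{J_p}\|\theta f\|_p$. Then $p^3\int_{J_p}A\le1$. Use the last inequality on $J_p$ with exponent $2p$, together with Nash's inequality $\|V\|_2^4\le C\|\nabla V\|_2^2\|V\|_1^2$. This gives $a_{2p}\le(Cp^3\Lambda)^{1/2p}a_p$. Iterating from $p=2+\log\Lambda$, we obtain $f(x_0,t)\le Ca_p$. Now use \eqref{start} and let $\delta\to0$.\fin

The following estimate is the core of the paper.

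\begin{proposition}\label{Pkey}
There is $N=N(K,\tau,\gamma)$ such that $\|n(t)\|_2\le\Lambda(t)^N$ for $0<t<T'$.
\end{proposition}

\pf Fix $t_0$. Let $\Lambda=\Lambda(t_0)$ and $\rho=\Lambda^{-N_1}$, with $N_1$ to be chosen large. We write $a\lesssim b$ if $a\le(\Lambda|\log\rho|)^Cb$ with $C$ independent of $N_1$. For any fixed $\e>0$, such a factor is at most $\rho^{-\e}$ once $N_1$ is large. Suppose, for contradiction, that $\|n(t_0)\|_2>\rho^{-11}$.

\smallskip\noindent\textit{Step 1: a bubble with excess mass.}
Summing Lemma \ref{Lsmall} over a grid shows that some disc of radius $\rho^{10}$ has mass at least $\e_1$. Proposition \ref{Pbubble}, with $L=C\Lambda$, gives a bubble $(\lambda_0,\xi_0)$ with $\lambda_0\le C\rho^{10}$. By \eqref{S1},
\[
\int_{B_{\rho^7}(\xi_0)}n(t_0)\ge8\pi-C\rho^3.
\]
Lemma \ref{Llow} gives $n(t_0)\ge\Lambda^{-C}$ on $B_1$. In case $(c)$ this already contradicts $M\le8\pi$. In the other cases, $|\xi_0|\le1+I(t_0)^{1/2}$ implies $\omega\le C\log\Lambda$ on $B_1(\xi_0)$. So $n(t_0)\ge\Lambda^{-N_0}$ there, with $N_0$ independent of $N_1$.

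Translate so that $t_0=0$ and $\xi_0=0$. Define
\[
\chi(y)=(1-|y|^2/\rho^2)_+^2,\qquad Y(y)=y\,(1-|y|^2/\rho^2)_+,\qquad\Phi(\xi,t)=\int\chi(x-\xi)n(x,t)\,dx.
\]
Then $\nabla\chi=-4Y/\rho^2$. Since $\int\chi=\pi\rho^2/3$, for large $N_1$ we have
\begin{equation}\label{excess}
\Phi(0,0)\ge8\pi+\Lambda^{-N_0}\rho^2.
\end{equation}

\smallskip\noindent\textit{Step 2: the center.}
We work on $J=[0,\rho^2|\log\rho|]$. By the definition of $\Lambda$, this interval ends before the translated time $T'$, and $\int_JA\lesssim\rho^2$. Let $\theta_R(x)=\min\{|x|,(2R-|x|)_+\}$. For $\rho\le R\le\rho^{1/2}$, \eqref{S1} gives $\int\theta_R^2n(0)\lesssim R^4$. By \eqref{transport}, for these $R$ and all $t\in J$,
\begin{equation}\label{conc}
\int_{B_R}|x|^2n\lesssim R^4,\qquad\int_{B_{\rho/10}}n\ge7\pi,\qquad\int_{|x|>\rho/2}\frac n{|x|^2}\lesssim\frac1\rho.
\end{equation}
The third bound follows from the first and the mass bound.

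We have $D^2\chi\le-3\rho^{-2}\mathrm{Id}$ on $B_{\rho/5}$, and the mass in $B_{2\rho}\setminus B_{\rho/10}$ is $\lesssim\rho^2$. Therefore
\begin{equation}\label{concave}
D^2_\xi\Phi\le-\rho^{-2}\mathrm{Id}\quad\text{for }|\xi|\le\rho/10,\qquad|\nabla_\xi\Phi(0,t)|\lesssim1.
\end{equation}
So $\Phi(\cdot,t)$ has a unique maximum point $X(t)$ in this disc, and $|X|\lesssim\rho^2$. The implicit function theorem and \eqref{transport} give $|X'|\le CA^{1/2}$. From now on $y=x-X(t)$. Then
\begin{equation}\label{center}
\int Y(y)n=0,\qquad\int_{|y|<2\rho}|y|^2n\lesssim\rho^4.
\end{equation}

\smallskip\noindent\textit{Step 3: the virial inequality.}
Set $q(t)=\Phi(X(t),t)-8\pi$, $b=h+u$ and $\mathcal T=\int nY(y)\cdot b$. With $y'=x'-X$,
\[
\rho^2q'=\rho^2\int n\Delta\chi(y)+\frac2\pi\iint Y(y)\cdot\frac{y-y'}{|y-y'|^2}\,n(x)n(x')-4\mathcal T.
\]
Write $s=|y|^2/\rho^2$, $m=\int_{s<1}n$ and $\iota=\int_{s<1}sn$. The first term equals $16\iota-8m$. For $y,y'\in B_\rho$,
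\[
\frac{(Y(y)-Y(y'))\cdot(y-y')}{|y-y'|^2}=1-\frac{s+s'}2-\frac{\rho^2(s-s')^2}{2|y-y'|^2}\ge1-s-s'-\frac{y\cdot y'}{\rho^2}.
\]
These pairs thus contribute at least $\frac1\pi\big(m^2-2m\iota-\rho^{-2}|\int_{s<1}yn|^2\big)$. By \eqref{center}, $|\int_{s<1}yn|=|\int_{s<1}syn|\lesssim\rho^3$.

For the pairs with $|y|<\rho\le|y'|$, the identity in \eqref{center} allows us to add $y'/|y'|^2$ to the kernel. Since $|Y(y)|\le2|y||y-y'|/|y'|$,
\[
|Y(y)|\,\Big|\frac{y-y'}{|y-y'|^2}+\frac{y'}{|y'|^2}\Big|=\frac{|Y(y)||y|}{|y-y'||y'|}\le\frac{2|y|^2}{|y'|^2}.
\]
Their contribution is $\lesssim\rho^3$ in absolute value, by \eqref{conc} and \eqref{center}. As $m-8\pi\ge q$, we arrive at
\begin{equation}\label{virial}
\rho^2q'\ge\kappa(t)q-4\mathcal T-\rho^{5/2},\qquad\kappa=(m-2\iota)/\pi\ge6.
\end{equation}

\smallskip\noindent\textit{Step 4: $\mathcal T$ is almost a derivative.}
A direct estimate only gives $\int_J|\mathcal T|\lesssim\rho^4$, which could cancel the gain in \eqref{excess}. To do better, introduce the width
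\[
\ell(t)=\rho^3+\frac1{4\pi^2}\int\theta_\rho(y)n.
\]
It satisfies $\rho^3\le\ell\lesssim\rho^2$ and $|\ell'|\le CA^{1/2}$. Define
\[
\Xi=2\ell^2\eta(y/\rho)\frac y{|y|^2}\log\Big(1+\frac{|y|^2}{\ell^2}\Big),\qquad\psi=\nabla\cdot\Xi,\qquad\tilde c=c-U_{\ell,X}.
\]
For $|y|<\rho$ we have $\psi=4\ell^2/(\ell^2+|y|^2)$ and $\nabla\psi=-Q_{\ell,X}\,y$. On the support $|y|\le2\rho$, direct computation gives
\begin{equation}\label{psi}
\frac{|\Xi|}\ell+|\partial_\ell\Xi|+|\psi|\lesssim\frac\ell{\ell+|y|},\qquad|Q_{\ell,X}Y(y)+\nabla\psi|\lesssim\frac{\rho^2}{|y|}.
\end{equation}
Put
\[
\mathcal R=\int\big(nY(y)+\nabla\psi\big)\cdot b,\qquad\mathcal E=\int_{|y|<2\rho}\frac{\ell\,|\nabla\tilde c|}{\ell+|y|}.
\]
Since $\nabla\cdot b=g$, we have $\mathcal T=\mathcal R+\tau\int\psi\dot c+\gamma\int\psi c$. By \eqref{cb}, $|\int\psi c|=|\int\Xi\cdot\nabla c|\lesssim\rho^4$.

The field $\psi\nabla U_{\ell,X}$ is the gradient of a compactly supported radial function of $y$. It is therefore orthogonal to the solenoidal field $u-X'$, and
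\[
\int\psi\,(\partial_t+u\cdot\nabla)U_{\ell,X}=-4\ell\ell'\int\frac\psi{\ell^2+|y|^2},\qquad\Big|\int\frac\psi{\ell^2+|y|^2}-4\pi\Big|\lesssim\rho^2.
\]
For $\tilde c$, integration by parts gives
\[
\int\psi\,(\partial_t+u\cdot\nabla)\tilde c=-\frac d{dt}\int\Xi\cdot\nabla\tilde c+\int\nabla\tilde c\cdot\big(\ell'\partial_\ell\Xi+\psi(u-X')\big).
\]
Altogether,
\begin{equation}\label{deriv}
\mathcal T=-\tau\frac d{dt}\Big(8\pi\ell^2+\int\Xi\cdot\nabla\tilde c\Big)+\mathcal R+\mathcal R_1,
\end{equation}
where $|\mathcal R_1|\lesssim A^{1/2}(\mathcal E+\rho^4)$ and $|\int\Xi\cdot\nabla\tilde c|\lesssim\rho^2\mathcal E$.

We also need bounds that hold at all times. By \eqref{cb}, $\mathcal E\lesssim\rho^2$. Trudinger's inequality, \eqref{h} and $a_1a_2\le a_1\log_+a_1+e^{a_2}$ give
\[
\int_{B_1}n|b|^2\le CA(1+H)\le CA^{3/2}.
\]
With \eqref{center} and $\|\psi\|_2\lesssim\rho^2$, this yields
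\begin{equation}\label{crude}
|\mathcal T|+|\mathcal R|+|\mathcal R_1|\lesssim\rho^2A^{3/4}\quad\text{on }J.
\end{equation}

\smallskip\noindent\textit{Step 5: good times.}
Call $t\in J$ \emph{good} if $A(t)\le\rho^{-\beta}$, where $\beta\in(0,1/10)$ is a small absolute constant. The good times form a closed set containing $0$. We claim that
\begin{equation}\label{good}
|\mathcal R|+|\mathcal R_1|+\mathcal E\le\rho^{9/4}\ \text{ at good times},\qquad\ell(0)\le\rho^{9/4}.
\end{equation}
In this step $O_*$ denotes any quantity bounded by $\rho^{12/5-C_0\beta}$ for large $N_1$, with $C_0$ absolute.

By \eqref{conc}, a disc centered at $0$ of radius $\lesssim\rho^2$ has mass at least $\e_1$. At a good time, Proposition \ref{Pbubble} with $L=C\rho^{-\beta}$ gives a bubble with $\lambda+|\xi|\lesssim\rho^2$. At $t=0$ we use $(\lambda_0,0)$. Let $p=2/\beta$. By \eqref{h}, $\|b\|_{L^p(B_1)}\le C\rho^{-\beta}$, so $\langle1+|b|\rangle_{3,\Omega_j}\le C(\rho r_j)^{-\beta}$. Use the first bound in \eqref{S1} for $r_j\le\rho^{8/5}$ and the second for larger $r_j$. Summing,
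\begin{equation}\label{first}
\int_{B_{2\rho}(\xi)}|n-Q_{\lambda,\xi}|\,|x-\xi|\,(1+|b|)=O_*.
\end{equation}
By \eqref{concave} and the oddness of $Y$,
\[
|X-\xi|\le\rho^2|\nabla_\xi\Phi(\xi,t)|=4\Big|\int(n-Q_{\lambda,\xi})Y(x-\xi)\Big|=O_*.
\]
Also $\int\theta_\rho(x-\xi)Q_{\lambda,\xi}=4\pi^2\lambda+O(\lambda^2/\rho)$, so \eqref{first} gives $|\ell-\lambda|=O_*$. In particular $\ell(0)=O_*$.

Let $V_{\lambda,\xi}=Q_{\lambda,\xi}Y(x-\xi)$. Since $Y$ is Lipschitz and $\int_{B_1}n|b|\le CA^{3/4}$, \eqref{first} gives $\mathcal T=\int V_{\lambda,\xi}\cdot b+O_*$. The derivatives with respect to the parameters satisfy
\[
|\partial_{\lambda,\xi}V_{\lambda,\xi}|\le\frac{C\lambda}{(\lambda+|x-\xi|)^3},\qquad|\partial_{\lambda,\xi}\nabla U_{\lambda,\xi}|\le\frac C{(\lambda+|x-\xi|)^2}.
\]
Both have $L^{p'}$ norm at most $C\lambda^{-\beta}$. Move the parameters along the segment from $(\lambda,\xi)$ to $(\ell,X)$. At position $\sigma\in(0,1)$ the width is at least $\sigma\rho^3$, so integration in $\sigma$ gives
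\[
\|V_{\lambda,\xi}-V_{\ell,X}\|_{p'}+\|\nabla U_{\lambda,\xi}-\nabla U_{\ell,X}\|_{p'}=O_*.
\]
With the last bound in \eqref{psi}, this shows that $\mathcal R=O_*$. With \eqref{Sc} and the Cauchy-Schwarz inequality, it shows that $\mathcal E=O_*$, and hence $\mathcal R_1=O_*$. Fixing $\beta$ small proves \eqref{good}.

\smallskip\noindent\textit{Step 6: conclusion.}
The integral of $A^{3/4}$ over the times that are not good is at most $\rho^{\beta/4}\int_JA\lesssim\rho^{2+\beta/4}$. Given $t\in J$, integrate \eqref{deriv} from $0$ to the last good time $t'\le t$, and use \eqref{crude} on $(t',t)$. The term $-8\pi\tau\ell(t')^2$ is negative and can be dropped. By \eqref{crude} and \eqref{good},
\[
\int_0^t\mathcal T\lesssim\rho^{4+\beta/4}.
\]
For large $N_1$, \eqref{excess} and \eqref{virial} now give
\[
q(t)\ge\tfrac12\Lambda^{-N_0}\rho^2+\rho^{-2}\int_0^t\kappa q.
\]
So $q$ stays positive, and $q(t)\ge\frac12\Lambda^{-N_0}\rho^2e^{6t/\rho^2}$. At the right endpoint of $J$ this is $\frac12\Lambda^{-N_0}\rho^{-4}>K$, contradicting $q\le M$. The proposition follows with $N=11N_1$.\fin

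\begin{theorem}[A priori estimates]\label{Tapriori}
Under Condition A there are $C,\alpha>0$, depending only on $K,\tau,\gamma$, such that for $0\le t<T$,
\begin{equation}\label{log}
\int_0^tA\le C\log\Big(2+\frac1{T-t}\Big),\qquad\int_t^TA^{1/2}\le C(T-t)^{1/4},\qquad\int_0^T\|n\|_2^\alpha\le C.
\end{equation}
Moreover, $F(0)\ge-C\log(2+1/T)$.
\end{theorem}

\pf Fix $T'<T$. We first show that
\begin{equation}\label{logs}
H+\|\nabla c\|_2+F_-\le C\log\Lambda\quad\text{on }(0,T').
\end{equation}
For $H$, use Jensen's inequality and Proposition \ref{Pkey}. Next, $\|\nabla c\|_4\le C\|c\|_{H^2}\le\Lambda^C$. Interpolating with \eqref{cb} for $q=2-1/\log(e\Lambda)$ bounds $\|\nabla c\|_2$. For $p=2+\log\Lambda$ we have $\int nc\le\|n\|_{p'}\|c\|_p\le C\log\Lambda$. Finally, $-n\log n\le4n\log\jx+\jx^{-4}$, whose integral is at most $C\log(2+I)$. This proves \eqref{logs}.

Let $\Gamma=\log(3+\mathcal B(T'))$ and $\sigma=1/(16N)$. Lemma \ref{Lbasic} and H\"older's inequality give
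\[
\|u(t)\|_\infty\le C+C\int_0^t\min\big\{s^{-1},\,s^{\sigma-1}\|n(t-s)\|_2^{2\sigma}\big\}\,ds.
\]
By \eqref{weak}, $\int_0^{T'}\|n\|_2^{8\sigma}\le\int_0^{T'}\Lambda^{1/2}\le Ce^\Gamma$. Split the integral at $s=e^{-\Gamma/\sigma}$ and apply Young's convolution inequality. We get $\int_0^{T'}\|u\|_\infty^4\le C\Gamma^4$. With \eqref{logs} and \eqref{weak}, it follows that $\int_0^{T'}(A-D)\le C\Gamma^4$. Then \eqref{energy} gives $\mathcal B(T')\le C\Gamma^4+2(F(0)-F(T'))$. The term $\Gamma^4$ can be absorbed, so
\[
\mathcal B(s)\le C+4(F(0)-F(s))\qquad\text{for every }s<T.
\]
Let $0\le t<T'<T$. By \eqref{weak}, there is $s\in(t,T')$ with $\Lambda(s)\le C(1+\mathcal B(T'))/(T'-t)$. Using \eqref{logs} at $s$, we find
\begin{equation}\label{iter}
0\le\mathcal B(t)\le4F(0)+\tfrac12\mathcal B(T')+C\log\Big(2+\frac1{T'-t}\Big).
\end{equation}
Iterate this along $t_j=t+(1-2^{-j})(T-t)/2$. Since $F(0)\le K$ and $\sup_j\mathcal B(t_j)<\infty$, we obtain the first estimate in \eqref{log}.

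The other two follow by summing over the dyadic intervals that accumulate at $T$. For the second we use the Cauchy-Schwarz inequality. For the third we take $\alpha=1/(2N)$ and note that, by \eqref{weak}, $\int_J\Lambda^{1/2}\le C(|J|(1+\mathcal B(T')))^{1/2}$ for an interval $J$ with right endpoint $T'$. Finally, \eqref{iter} with $t=0$ and $T'=T/2$ bounds $F(0)$ from below.\fin

\section{Blow-up and global-in-time solutions}\label{S5}

\begin{theorem}[Finite-time blow-up]\label{Tblow}
Given $K\ge2$ and $T>0$, there is $F_*=F_*(K,T,\tau,\gamma)$ with the following property. If \eqref{data} and \eqref{K} hold, $n_0\ge e^{-K(1+|x|^2)}$ and $F(0)<-F_*$, then $T_{\max}<T$.

In particular, for every $\phi$, $\zeta_0$, $T>0$ and $M>8\pi$, there are smooth data $n_0,c_0$ with $\int n_0=M$ and $\inf\jx^6n_0>0$ for which $T_{\max}<T$.
\end{theorem}

\pf We may assume $T\le1$. Suppose that $T_{\max}\ge T$, and let $T_*\le T$ be maximal with $I\le4K$ on $[0,T_*)$. Condition A holds there with constant $4K$. If $T_*<T$, then \eqref{transport} and \eqref{log} give
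\[
K^{1/2}\le I(T_*)^{1/2}-I(0)^{1/2}\le CT_*^{1/4}.
\]
So $T_*$ has a positive lower bound depending only on $K,T,\tau,\gamma$. Theorem \ref{Tapriori} then bounds $F(0)$ from below, which proves the criterion.

For the examples, fix $m\in(8\pi,M)$ and a standard mollifier $\varphi_\lambda$. Take
\[
n_0=m\varphi_\lambda+\tfrac2\pi(M-m)\jx^{-6},\qquad c_0=8\pi(1-\Delta)^{-1}\varphi_\lambda.
\]
Since $\int\varphi_\lambda(1-\Delta)^{-1}\varphi_\lambda=\frac1{2\pi}\log\frac1\lambda+O(1)$, we have
\[
F(0)\le(2m-4m+16\pi)\log\tfrac1\lambda+C\to-\infty\quad(\lambda\to0).
\]
The other hypotheses hold with $K$ independent of $\lambda\in(0,1)$.\fin

To describe the singularity we need a local regularity criterion.

\begin{lemma}\label{Lreg}
Let $T=T_{\max}<\infty$. There is $\e_0>0$ with the following property. If $\int_{B_{2r}(x_0)}n\le\e_0$ on $[t_1,T)$ for some $r,t_1>0$, then $n$ and $\|\nabla c\|_{L^5(B_{r/4}(x_0))}$ are bounded for $x\in B_{r/4}(x_0)$ and $t\in[t_1,T)$. The bounds do not depend on $x_0$.
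\end{lemma}

\pf Lemma \ref{Lbasic} applies, since its proof only uses \eqref{K}. Let $\theta=\eta((x-x_0)/r)$, $f=\theta^2n$ and $w=\theta^2c$. Constants $C'$ may depend on $r$ and $t_1$, while constants $C$ do not. By \eqref{cb} and interpolation,
\[
\|\theta^2\nabla c\|_{12}\le\delta\|D^2w\|_3+C'_\delta,\qquad\|\theta\nabla c\|_3^2\le\|\theta^2\nabla c\|_{12}\|\nabla c\|_{12/7}.
\]
Together with $\|u\|_4\le C$, these control the transport and cutoff terms in the equation for $w$. Maximal regularity then gives $\int_{t_1}^t\|D^2w\|_3^3\le C\int_{t_1}^t\|f\|_3^3+C'$. Next,
\begin{align*}
\frac d{dt}\int\theta^6n^2+2\int\theta^6|\nabla n|^2&=\int n^2\big(\Delta\theta^6+\nabla\theta^6\cdot(u+\nabla c)-\theta^6\Delta c\big)\\
&\le C\|f\|_3^3+C\|D^2w\|_3^3+C'.
\end{align*}
The embedding $W^{1,1}\subset L^2$, applied to $f^{3/2}$, gives $\|f\|_3^3\le C\e_0\int\theta^6|\nabla n|^2+C'$. For small $\e_0$, it follows that $n$ is bounded in $L^2(B_r(x_0))$. After localization to this disc, $c$ solves a heat equation with source bounded in $L^{3/2}$. So $\nabla c$ is bounded in $L^5(B_{r/2}(x_0))$. The drift $u+\nabla c$ is thus locally in $L^\infty_tL^5_x$, and local boundedness for linear parabolic equations \cite[Chapter III]{LSU} finishes the proof.\fin

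\begin{theorem}[Structure of the singularity]\label{Tstruct}
Assume \eqref{data} and $T=T_{\max}<\infty$. Suppose that $\inf\jx^Kn_0>0$ for some $K$, or that $\sup_{t<T}I(t)<\infty$. Then there are $J\ge1$ distinct points $x_j$ and integers $k_j\ge1$ such that:
\begin{itemize}
\item[$(i)$] As $t\to T$, $n(t)\rightharpoonup n_T+\sum_{j=1}^J8\pi k_j\delta_{x_j}$ against bounded continuous functions, with $n_T\in L^1$. Away from the $x_j$ the convergence is locally uniform and $n_T>0$.
\item[$(ii)$] The blow-up is of type II: $\limsup_{t\to T}(T-t)\|n(t)\|_\infty=\infty$.
\item[$(iii)$] $\zeta(t)$ converges in $L^q$ for $1\le q<2$, and $u(t)\to u(T)$ in $L^p$ for $2<p<\infty$. Moreover,
\[
(e^{\e\Delta}u(T))(x_j)=\big(k_j\nabla\phi(x_j)+o(1)\big)\log(1/\e)\qquad(\e\to0).
\]
In particular, $\|u(t)\|_\infty\to\infty$ as $t\to T$ if $\nabla\phi(x_j)\ne0$ for some $j$.
\end{itemize}
\end{theorem}

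\pf At positive times $n$ has a Gaussian lower bound, since its drift is bounded on compact subintervals of $[0,T)$ \cite{Aro}. After shifting the initial time if necessary, Condition A therefore holds for some $K$.

\smallskip\noindent\textit{Step 1: the limit measure.}
By \eqref{transport} and \eqref{log}, $I$ is bounded and $n(t)$ converges narrowly to a measure $\nu_*$. Let $\{x_j\}$ be the finite set of points with $\nu_*(\{x\})\ge\e_0$. Lemma \ref{Lreg} applies near every other point, and uniformly near infinity. So the set is not empty. Away from it, the H\"older estimates and Harnack's inequality for linear equations \cite{Aro,LSU} give locally uniform convergence to a positive function $n_T$.

Fix one of the $x_j$, place it at the origin, and let $m=\nu_*(\{0\})$. Define
\[
G(t)=(T-t)A(t)+\int_t^T\Big(\frac{T-s}{T-t}\Big)^{1/2}A(s)\,ds.
\]
By Fubini's theorem and \eqref{log}, for small $\e$,
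\begin{equation}\label{G}
\int_0^{T-\e}\frac{G(t)}{T-t}\,dt\le C\log\frac1\e.
\end{equation}
So there are sequences $t_k\to T$ on which $G$ is bounded. Take any such sequence and set $r_k^2=T-t_k$. For $-1\le s<0$ let
\[
(n_k,c_k,u_k)(y,s)=(r_k^2n,\,c,\,r_ku)(r_ky,T+r_k^2s),\qquad A_k(s)=r_k^2A(T+r_k^2s).
\]
Then $A_k(-1)+\int_{-1}^0|s|^{1/2}A_k\le C$, and hence $\int_{-1}^sA_k^{1/2}\le C(1+s)^{1/2}$. In particular $\int_{-1}^0\|u_k\|_\infty^2\le Cr_k$, and
\begin{equation}\label{equi}
\Big|\int\theta n_k(s)-\int\theta n_k(-1)\Big|\le C\|\nabla\theta\|_\infty(1+s)^{1/2}.
\end{equation}
The same argument gives equicontinuity on $[-1,0]$. Along a subsequence, $n_k(s)\rightharpoonup\nu_s$ vaguely for every $s$, where $\nu_s$ is continuous in $s$ and $\nu_0=m\delta_0$. Taking $\theta=\eta(\cdot/R)$ and $R\to\infty$ shows that each $\nu_s$ has mass $m$. By Proposition \ref{Pquant}, $\nu_{-1}$ is the sum of a function $f$ and finitely many atoms with masses in $8\pi\N$.

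\smallskip\noindent\textit{Step 2: $f=0$.}
Let $y_0$ be a point that is not an atom of $\nu_{-1}$. Apply \eqref{equi} with $\theta=\eta((\cdot-y_1)/R)$, where $|y_1|=3R$ is large. It shows that $\int_{B_1(y_1)}n_k(s)<\e_1/2$ for all $s$ and all large $k$. Join $y_0$ to $y_1$ by a smooth path avoiding the atoms. Choose $a<1/16$ so that closed discs of radius $16a$ centered on the path have $\nu_{-1}$-mass less than $\e_1/2$. By \eqref{equi}, the discs of radius $8a$ have $n_k(s)$-mass at most $\e_1$ on a fixed short interval starting at $s=-1$. Let $\xi(s)$ run through the path during this interval and then stay at $y_1$.

Lemma \ref{Lsmall} bounds $\Delta c_k$ in $L^2(B_{4a}(\xi))$ by $C(1+A_k^{1/2})$. By \eqref{cb} and the Sobolev-Poincar\'e inequality, $c_k$ minus its mean is bounded in the same space. An integration by parts gives
\[
\int_{B_{2a}(\xi(s))}|\nabla c_k|^2\le C\big(1+A_k(s)^{1/2}\big).
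\]
Let $\theta=\eta((y-\xi(s))/a)$, $w=\log(1+n_k/\delta)$ and $\vartheta=n_k/(n_k+\delta)$. Then
\begin{align*}
\frac d{ds}\int\theta^2w&=\int\theta^2(\xi'-u_k)\cdot\nabla w+\int(\theta^2\nabla w-\nabla\theta^2)\cdot(\nabla w-\vartheta\nabla c_k)\\
&\ge-C\big(1+\|u_k\|_\infty^2+A_k^{1/2}\big),
\end{align*}
with $C$ independent of $\delta$ and $k$. Integrating in $s$,
\[
\int\theta^2w\,\Big|_{s=-1}\le C+\delta^{-1}\int_{B_{r_k}(r_ky_1)}n_T.
\]
The last integral tends to $0$, because $n_T\in L^1$. Thus $\int_{B_a(y_0)}\log(1+f/\delta)\le C$ for all $\delta>0$, and $f=0$ near $y_0$. So $\nu_{-1}$ is purely atomic and $m\in8\pi\N$. This proves $(i)$ and $(ii)$.

\smallskip\noindent\textit{Step 3: $\nu_{-1}=m\delta_0$.}
By Fatou's lemma, $\liminf_kG(T+r_k^2s)<\infty$ for almost every $s$. Step 2, applied to these times, shows that $\nu_s$ is purely atomic for almost every $s$.

Let $v_k$ be the rescaled cell velocity and $g_k=\Delta c_k+n_k$. On compact subintervals of $(-1,0)$, the integral $\iint(n_k|v_k|^2+g_k^2)$ is bounded. Passing to a subsequence, $g_k\rightharpoonup\bar g$ in $L^2$ and $n_kv_k\rightharpoonup\bar v\,\nu_sds$, with $\bar v\in L^2(\nu_sds)$, on each such interval. Apply $\Delta$ to the identity $g_k=\tau(\partial_sc_k+u_k\cdot\nabla c_k)+\gamma r_k^2c_k$. The terms $u_k\cdot\nabla c_k$ and $r_k^2c_k$ tend to $0$ in $L^1_{loc}$, by \eqref{cb}. In the limit,
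\[
\partial_s\bar g-\tau^{-1}\Delta\bar g=\partial_s\nu_s=-\nabla\cdot(\bar v\nu_s).
\]
Let $Z_\e(y)=y\,\eta_0(\log|y|/\log\e)$, where $\eta_0$ is smooth, vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Then $Z_\e$ is supported in $\overline{B_\e}$, $|\nabla Z_\e|\le C$, $\nabla Z_\e(0)=\mathrm{Id}$ and $\|Z_\e\|_{H^2}\to0$. For a test vector field $\Theta$, test the equation for $\bar g$ with
\[
\varphi_\e(y,s)=\int Z_\e(y-y')\cdot\Theta(y',s)\,d\nu_s(y').
\]
Young's inequality and the equation for $\nu_s$ show that $\partial_s\varphi_\e$ and $\Delta\varphi_\e$ tend to $0$ in $L^2$. Also $\nabla\varphi_\e\to\nu_s(\{y\})\Theta$ pointwise and boundedly. Hence $\iint\nu_s(\{y\})\,\Theta\cdot\bar v\,d\nu_sds=0$ for all $\Theta$. Since $\nu_s$ is atomic, $\bar v=0$. So $\nu_s$ is constant, and $\nu_{-1}=\nu_0=m\delta_0$.

\smallskip\noindent\textit{Step 4: the velocity.}
The convergence of $\zeta$ and $u$ follows from Lemma \ref{Lbasic} and the Hardy-Littlewood-Sobolev inequality. As $u^R$ and $e^{t\Delta}u_0$ are bounded,
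\[
(e^{\e\Delta}u(T))(0)=O(1)+\int_0^T\frac{W_\e(t)\,dt}{T-t+\e},\qquad W_\e(t)=\int\mathcal O\Big(\frac x{\sqrt{T-t+\e}},1\Big)\nabla\phi\;n(t)\,dx.
\]
The vector $W_\e$ is bounded. Fix $L$, and let $t\to T$ and $\e\to0$ with $G(t)\le L$. By Step 3, a mass $m+o(1)$ lies within distance $o(\sqrt{T-t})$ of the origin. By Step 1 and the decay of $\mathcal O$, the remaining mass contributes $o(1)$. Thus $W_\e(t)\to\frac m{8\pi}\nabla\phi(0)$.

The measure $dt/(T-t+\e)$ has total mass $\log(1/\e)+O(1)$. By \eqref{G}, it gives the set $\{G>L\}$ mass at most $1+CL^{-1}\log(1/\e)$. Letting $\e\to0$ and then $L\to\infty$ proves the expansion in $(iii)$. If $\nabla\phi(0)\ne0$, then $u(T)\notin L^\infty$, and $\|u(t)\|_\infty\to\infty$ by lower semicontinuity.\fin

\begin{theorem}[Global solutions]\label{Tglobal}
If \eqref{data} holds and $M\le8\pi$, then $T_{\max}=\infty$.
\end{theorem}

\pf Suppose not. After a time shift, Condition A holds in case $(c)$. The proof of Theorem \ref{Tstruct} used its hypotheses only through Condition A. It therefore gives $M\ge8\pi+\int n_T>8\pi$, a contradiction.\fin

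\begin{remark}
\begin{itemize}
\item[$(i)$] (Gravity) Let $\nabla\phi$ be a nonzero constant. Theorem \ref{Tstruct} applies to the examples of Theorem \ref{Tblow}. So for every $M>8\pi$ the fluid velocity can blow up in finite time, even if the fluid starts from rest. If $M\le16\pi$, there is exactly one singular point, and its mass is $8\pi$.
\item[$(ii)$] (What remains open) For $M>8\pi$ and $n_0$ without an algebraic lower bound, we have not excluded that $I(t)$ becomes unbounded in finite time. We also do not know whether $k_j\ge2$ occurs when $\nabla\phi(x_j)\ne0$. Domains with boundary are not covered.
\end{itemize}
\end{remark}

\end{document}
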